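\documentclass[a4paper,UKenglish]{lipics-v2021}

\title{Word equations in the free group with boundedly many occurrences of variables are decidable in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Word equations in the free group in linear time}

\nolinenumbers
\hideLIPIcs

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Ocomp}{\mathcal O}
\DeclareMathOperator{\pc}{pc}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\maketitle

\begin{abstract}
We show that satisfiability of a system of word equations in a free group can be decided in time $f(m)\cdot n$, where $n$ is the length of the system, $m$ is the number of occurrences of variables in it and $f$ is a computable function.
Nothing is assumed about the shape of the equations.
Thus for every fixed system the coefficients that make it satisfiable are recognised in linear time, and we deduce the same for every set defined by a positive first-order formula.
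Unless $\mathsf{FPT}=\mathsf{W[1]}$, no such bound holds in free monoids or with $m$ replaced by the number of variables, even if $n$ is replaced by a polynomial.
The algorithm alternates between cutting the equations along long non-periodic subwords of the coefficients and shortening long periodic subwords.
\end{abstract}

\section{Introduction}

\subparagraph{Word equations in the free group}
A system of word equations in a free group $F$ is a finite set of equalities between products of variables, inverses of variables and elements of $F$, called coefficients.
It is satisfiable if some substitution of elements of $F$ for the variables makes all equalities true.
Makanin proved that satisfiability is decidable~\cite{Mak}, and Razborov described the solution sets~\cite{Raz}.
The problem is in $\mathsf{PSPACE}$~\cite{DGH}.
It is $\mathsf{NP}$-hard already for quadratic equations, in which every variable occurs twice~\cite{KLMT}.
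A recent account of the subject can be found in~\cite{DNT}.

In many applications the shape of the system is fixed and only the coefficients vary.
One asks, for instance, whether a given word has the form $X^2Y^3Z^5$, or whether it is the image of a fixed word under an endomorphism.
Efficient algorithms for such questions have been found class by class.
For one variable, the line of work started by Lyndon~\cite{Lyn} led to a polynomial-time algorithm of Bormotov, Gilman and Myasnikov~\cite{BGM} and then to the $\Ocomp(n^2m)$ algorithm of Ferens and Je\.z~\cite{FJ}.
Here $n$ is the length of the equation and $m$ is the number of occurrences of the variable.
Ciobanu~\cite{Cio} gave polynomial-time algorithms for some instances of the endomorphism problem.

For quadratic equations with a bounded number of variables, polynomial-time algorithms are due to Ol'shanskii~\cite{Ols} and to Grigorchuk and Kurchanov~\cite{GK}; see also~\cite{LM}.
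Like Wicks' test for commutators~\cite{Wic}, they search through the ways of cutting the coefficients into subwords, and the degree of the polynomial grows with the equation.
A bound $n^{g(m)}$ of the same kind for general systems can be extracted from the cut equations of Kharlampovich and Myasnikov~\cite{KM}.
We know of no earlier bound for general systems whose degree is independent of the system.

\subparagraph{Our results and proof outline}
We show that the degree can always be taken to be one.

\begin{theorem}\label{thm:main}
There is a computable function $f$ and an algorithm which, given a system of word equations in a free group of length $n$ and with $m$ occurrences of variables, decides in time $f(m)\cdot n$ whether it has a solution.
\end{theorem}

We use the RAM model, in which operations on letters and on $\Ocomp(\log n)$-bit numbers take constant time.
The function $f$ that we obtain is enormous and we do not estimate it.
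By $\mathsf{NP}$-hardness it cannot be a polynomial unless $\mathsf P=\mathsf{NP}$.
The algorithm decides satisfiability and does not describe all solutions, so it does not replace the algorithm of~\cite{FJ} for one variable.

Combined with theorems of Merzlyakov and Sela, Theorem~\ref{thm:main} extends to any fixed number of quantifier alternations.
A formula is \emph{positive} if it is built from equations using $\wedge,\vee,\exists,\forall$.

\begin{corollary}\label{cor:positive}
Let $F$ be a free group of finite rank at least two and let $\Phi(P_1,\dots,P_l)$ be a fixed positive formula.
Given $p_1,\dots,p_l\in F$, one can decide in linear time whether $\Phi(p_1,\dots,p_l)$ holds in $F$.
\end{corollary}

We do not know whether negations can be allowed.

To prove Theorem~\ref{thm:main}, we bring the system to a form in which every equation is a \emph{triangle} $XYZ=1$ or a \emph{link} $X=aY$.
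Progress is measured by the number of triangles.
We first show that a satisfiable system has a solution in which every value is a concatenation of boundedly many subwords of the coefficients.
This gives running time $n^{g(m)}$, because the locations of these subwords have to be guessed.
The rest of the proof removes this search.

We look at boundedly many windows in the coefficients, whose length is a small fixed fraction of the total, and call the non-periodic ones \emph{anchors}.
An anchor has boundedly many occurrences in the coefficients.
So if a subword used by the solution contains many anchors, there are boundedly many candidates for its middle part and for the way in which this part cancels.
Guessing them cuts each equation into smaller ones.
A triangle produces at most one equation with three occurrences of variables, so the number of triangles does not grow.
If it does not drop either, and no variable becomes known, then the coefficients can be conjugated to words with few anchors.
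We normalise the system in advance so that this is possible only when the coefficients themselves have few anchors.

In that remaining case the coefficients consist of boundedly many periodic parts.
We then shorten them by a constant factor, without branching and without affecting satisfiability.
This can happen logarithmically many times, but the costs form a geometric series.

\subparagraph{Connection to word equations in the free monoid}
Ferens and Je\.z~\cite{FJ} discuss the intuition that inverses should make equations easier.
For our parameter this is now a theorem, under the standard assumption $\mathsf{FPT}\neq\mathsf{W[1]}$.
The parameter also cannot be weakened to the number of variables.

\begin{proposition}\label{prop:hard}
Satisfiability of systems of word equations is $\mathsf{W[1]}$-hard
\begin{enumerate}
\item in the free monoid on three letters, parameterised by the number of occurrences of variables;
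\item in the free group of rank three, parameterised by the number of variables.
\end{enumerate}
\end{proposition}

Hardness results like the first item are known for pattern matching with variables~\cite{FSV}; we include a short proof.

\subparagraph{Origins of the techniques}
Section~\ref{sec:pieces} combines the linear-algebra bound on the exponent of periodicity~\cite{KP,DGH} with Plandowski's factorisations defined by the words next to cuts~\cite{Pla}.
The difference is that we measure length in subwords of the coefficients instead of letters.
The conclusion of that section is close to the cut-equation theorem of~\cite{KM}, which we do not use.
Counting triangles while cutting a presentation goes back to Dunwoody~\cite{Dun} and to Delzant and Potyagailo~\cite{DP}.
Exponents are shortened by simultaneous Diophantine approximation, in the manner of Frank and Tardos~\cite{FT}.
The only external result on equations needed for Theorem~\ref{thm:main} is Makanin's theorem, applied to systems of bounded length.

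\section{Definitions and preliminaries}

\subsection{Notions}

\subparagraph{Words and the free group}
The finite alphabet $\Sigma$ has an involution $\alpha\mapsto\ov\alpha\neq\alpha$, extended to words by $\ov{uv}=\ov v\,\ov u$.
Subwords are contiguous.
A word is \emph{reduced} if it has no subword $\alpha\ov\alpha$, and $c$ is \emph{cyclically reduced} if $cc$ is reduced.
The free group $F$ consists of the reduced words, $\ov w$ is the inverse of $w$, and $1$ is the empty word.
Products are taken in $F$, and we speak of a \emph{concatenation} when nothing cancels.
A product $w_1\cdots w_l$ is a concatenation of $l$ possibly empty subwords, one from each $w_i$.

A word has \emph{period} $p$ if any two of its letters at distance $p$ are equal.
In particular, every word of length at most $p$ has period $p$.
By the Fine--Wilf lemma, a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$.
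A nonempty word is \emph{unbordered} if no nonempty proper prefix of it is also a suffix.
The lexicographically least rotation of a primitive word is unbordered.
Least rotations, least periods and all occurrences of one word in another can be computed in linear time by standard algorithms.

In the Cayley tree of $F$, the path from $g$ to $g'$ spells $\ov gg'$.
Every $w\neq1$ translates a line in this tree, its \emph{axis}.
Write $\ov gwg$ as a concatenation $pc\ov p$ with $c$ cyclically reduced.
Then $p$ spells the path from $g$ to the axis of $w$, and up to rotation $c$ does not depend on $g$.

\subparagraph{Bounded quantities}
Throughout, $m$ is the number of occurrences of variables in the system under discussion, also called its \emph{size}.
A number is \emph{bounded} if it is at most a computable function of $m$.
From now on, \emph{linear time} means a bounded multiple of the length of the system.
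Variables that do not occur are discarded.

\begin{lemma}\label{lem:makanin}
From $s$ one can compute a number $s'$ such that every satisfiable system of length at most $s$ has a solution whose values have length at most $s'$ and use only letters of the system and their inverses.
\end{lemma}
\begin{proof}
Erasing all other letters preserves solutions.
Up to renaming there are finitely many systems of length at most $s$.
Makanin's algorithm~\cite{Mak} tells which of them are satisfiable, and for those a solution can be found by exhaustive search.
\end{proof}

\subsection{Triangular systems}

A \emph{term} is a variable or the inverse of a variable.
An equation with $k$ occurrences of variables has \emph{excess} $\max(0,k-2)$, and the excess of a system is the sum over its equations.

\emph{Elimination} is the following procedure.
While some equation has exactly one occurrence of a variable, compute the value of this variable and substitute it everywhere.
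Equations without variables are evaluated and removed, and the system is rejected if one of them is false.
Elimination takes linear time, preserves satisfiability and does not increase the excess.

A system is \emph{triangular} if each of its equations is a \emph{triangle} $XYZ=1$ or a \emph{link} $X=aY$.
Here $X,Y,Z$ are terms, not necessarily distinct, and $a\in F$ is the \emph{label} of the link.

\begin{lemma}\label{lem:triangular}
A system of excess $\tau$ can be transformed in linear time into an equisatisfiable triangular system of bounded size with at most $\tau$ triangles, or rejected as unsatisfiable.
\end{lemma}
\begin{proof}
After elimination, each equation can be rotated to the form $a_1X_1\cdots a_kX_k=1$ with $k\ge2$.
Introduce fresh variables and links $Y_i=a_iX_i$.
For $k=2$ the equation $Y_1\cdots Y_k=1$ is a link with empty label.
For $k\geq3$ it splits into $k-2$ triangles, using $k-3$ further variables.
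\end{proof}

Substituting a word for a variable in a triangular system turns a triangle with one occurrence of this variable into a link.
So substitution followed by elimination yields a triangular system again, with fewer variables, no more triangles and no larger size.

\subparagraph{Sides and legs}
We read a link as $\ov XaY=1$, so that every equation of a triangular system $\Sy$ has three \emph{sides} $s_1,s_2,s_3$, each a term or a label.
Replace each equation by
\[
s_1=P\,\ov{P'},\qquad s_2=P'\,\ov{P''},\qquad s_3=P''\,\ov P,
\]
with three fresh variables, called \emph{legs}.
The resulting system $\Sy^*$ has at most $2m$ equations, and its solutions restrict to solutions of $\Sy$.

Conversely, under a solution of $\Sy$ the three sides of an equation trace a tripod in the Cayley tree, possibly degenerate, and each edge of the tripod is traversed by exactly two sides.
Let the legs spell the paths from the three tips to the centre.
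This gives a solution of $\Sy^*$ in which all right-hand sides are concatenations, and we call such a solution \emph{reduced}.
A solution of $\Sy^*$ is \emph{shortest} if it minimises the total length of the values of all variables, including the legs.
A shortest solution is reduced, because the centre is the only vertex that minimises the sum of distances to the tips.

\subsection{Tight systems}

Multiplying the variables by constants changes the labels but not the satisfiability.
We use this to remove the irrelevant parts of the labels.

The \emph{end graph} of a triangular system has the terms as vertices; one should think of $X$ as the beginning of $X$ and of $\ov X$ as its end.
A triangle $XYZ=1$ contributes three \emph{plain} edges $\{\ov X,Y\}$, $\{\ov Y,Z\}$, $\{\ov Z,X\}$.
A link $X=aY$ contributes the plain edge $\{\ov X,\ov Y\}$ and an edge from $X$ to $Y$ with label $a$.
We regard plain edges as having the empty label.

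Let $g$ assign an element of $F$ to each term, with equal values at the two ends of every plain edge.
Put
\[
h'(X)=\ov{g(X)}\,h(X)\,g(\ov X).
\]
Then $h$ is a solution if and only if $h'$ solves the system in which each link $X=aY$ has the new label $\ov{g(X)}\,a\,g(Y)$.

A triangular system is \emph{tight} if every connected component of its end graph satisfies the following conditions.
\begin{description}
\item[(T1)] The edges with empty label connect the component.
\item[(T2)] If some label in the component begins with a letter $\alpha$ and ends with $\ov\alpha$, then some nonempty label in the component neither begins with $\alpha$ nor ends with $\ov\alpha$.
\end{description}

\begin{lemma}\label{lem:maketight}
A triangular system can be made tight in linear time, changing only its labels and preserving satisfiability.
\end{lemma}
\begin{proof}
Extend a spanning forest of the plain edges to a spanning forest of the end graph, and choose $g$ so that all labels in this forest become empty.
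This gives (T1).
While (T2) fails for a component and a letter $\alpha$, replace each label $w$ of this component by $\ov\alpha w\alpha$.
No label gets longer and at least one gets shorter.
If labels are stored as doubly linked lists, each such step takes bounded time.
\end{proof}

The point of tightness is that no simultaneous conjugation can remove an essential part of a label.

\begin{lemma}\label{lem:tight}
Let $w_1,\dots,w_l$ be the labels in one component of a tight system and let $g\in F$.
Then each $w_i$ is a concatenation of at most six subwords of the words $\ov gw_jg$ and their inverses.
\end{lemma}
\begin{proof}
Let $w_i=pc\ov p\neq1$ with $c$ cyclically reduced.
The word $\ov gw_ig$ contains a rotation of $c$, so $c$ is a concatenation of two of its subwords.
It suffices to show that $p$ needs at most two subwords.

Suppose that $p$ begins with $\alpha$, and take $w_j$ from (T2).
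Remove the edge from $1$ to $\alpha$ from the Cayley tree.
The axis of $w_i$ lies in the part containing $\alpha$, and the axis of $w_j$ lies in the other part.
Hence the path from $1$ to the axis of $w_i$, which spells $p$, is contained in the shortest path joining the two axes.
That path is covered by the two paths from $g$ to these axes, which spell prefixes of $\ov gw_ig$ and $\ov gw_jg$.
\end{proof}

\section{Word combinatorics}

This section shows how the exponents of powers in a solution and in the labels can be changed.

\subsection{Maximal powers}

Let $c$ be unbordered and cyclically reduced.
Any two occurrences of $c$ or $\ov c$ in a reduced word are disjoint.
Indeed, an overlap of two equal words would give a border, and an overlap of $c$ with $\ov c$ would be a nonempty reduced word equal to its inverse.
A \emph{$c$-block} of a reduced word is a maximal sequence of adjacent occurrences.
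It has the form $c^j$ with $j\neq0$, and $j$ is its \emph{exponent}.

For an odd function $\varphi\colon\mathbb Z\to\mathbb Z$, let $w^\varphi\in F$ be obtained from $w$ by replacing each block $c^j$ by $c^{\varphi(j)}$.
This operation commutes with inversion.

\begin{lemma}\label{lem:junction}
Let $s$ be the concatenation of $p$ and $q$.
There are integers $j=j'+j''+\eta$, where $|\eta|\le1$ and each of $j,j',j''$ is zero or the exponent of a block of $s,p,q$ respectively, such that $s^\varphi=p^\varphi q^\varphi$ for every odd $\varphi$ satisfying
\begin{equation}\label{eq:junction}
\varphi(j)=\varphi(j')+\varphi(j'')+\eta .
\end{equation}
\end{lemma}
\begin{proof}
If no block of $s$ has the junction of $p$ and $q$ in its interior, the blocks of $s$ are those of $p$ and $q$, and we take all four numbers to be zero.
Otherwise let $s=s_0c^js_1$ display that block.
Then $p=s_0c^{j'}c_1$ and $q=c_2c^{j''}s_1$, where $c_1,c_2$ are shorter than $c$ and $c_1c_2=c^\eta$.
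All other blocks lie in $s_0$ or $s_1$, and the claim follows.
\end{proof}

A reduced solution $h$ of $\Sy^*$ thus gives at most $2m$ \emph{junction conditions}~\eqref{eq:junction}, one for each equation.
If $\varphi$ satisfies them, then $X\mapsto h(X)^\varphi$ solves $\Sy^*$ with every label $a$ replaced by $a^\varphi$.

\subsection{Changing the exponents}

A \emph{piece} is a nonempty subword of a label or of the inverse of a label.

\begin{lemma}\label{lem:exponent}
There is a bounded integer $E\geq1$ with the following property.
Let $h$ be a shortest solution of $\Sy^*$, let $c$ be primitive and cyclically reduced, and suppose that $c^{e+1}$ is not a piece, where $e\geq0$.
Then $c^{E(e+1)}$ is not a subword of $h(X)$ for any term $X$ of $\Sy^*$.
\end{lemma}
\begin{proof}
Rotating $c$ changes the largest power of $c$ in a word by at most one, so at the cost of increasing $E$ we may assume that $c$ is unbordered.
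Let $J$ be the set of absolute values greater than $e$ of the exponents in the junction conditions.
Consider the odd functions $\varphi$ that are the identity on $[0,e]$ and vanish on all larger numbers outside $J$.
They do not change the labels.
In terms of the vector $v=(\varphi(j))_{j\in J}$, the junction conditions read $Av=b$.
The integer matrix $A$ has bounded dimensions and entries, and $\|b\|_\infty\le3e+1$.

The vector $v^*=(j)_{j\in J}$ is a solution.
Since $h$ is shortest, every exponent of a block in $h$ has absolute value in $[0,e]\cup J$, and $v^*$ is a coordinatewise minimal solution in $\mathbb N^J$.

By the decomposition of polyhedra and Cramer's rule~\cite{Sch}, we can write $v^*=v_0+\sum_{i\le|J|}\lambda_ir_i$ with real $\lambda_i\geq0$.
Here $v_0$ is a convex combination of vertices of $\{v\geq0:Av=b\}$, so its entries are at most a bounded multiple of $e+1$.
The $r_i$ are nonzero solutions of $Av=0$ in $\mathbb N^J$ with bounded entries.
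Minimality gives $\lambda_i<1$ for all $i$, and the bound follows.
\end{proof}

The next lemma changes the labels as well.
If all their exponents are close to multiples of a large number $t$, then $t$ can be varied.

\begin{lemma}\label{lem:rescale}
There are bounded integers $R\geq5$ and $\nu\geq1$ with the following property.
Let $c$ be unbordered and cyclically reduced and let $t\geq R$ be real.
Suppose that for every exponent $j$ of a $c$-block in a label there is an integer $\beta(j)$ with $|j-t\beta(j)|\le2t/R$.
Let $\theta\in\nu\mathbb Z$.
If $\Sy$ is satisfiable, then so is the system obtained by replacing every block $c^j$ in the labels by $c^{j+\theta\beta(j)}$.
\end{lemma}
\begin{proof}
The integer $\beta(j)$ is the one nearest to $j/t$, so we may regard $\beta$ as an odd function.
Take a reduced solution of $\Sy^*$ and list the nonzero absolute values of the exponents in its junction conditions.
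Let $u$ be the vector of those that come from some block of a label, and let $v$ be the vector of the others.
The identities $j=j'+j''+\eta$ take the form $Av+A'u=b$ with $\|b\|_\infty\leq1$.
The integer matrix $(A\mid A')$ has at most $2m$ rows and $6m$ columns, and the absolute values in each row sum to at most $3$.
Hence
\[
\|A(v/t)+A'\beta(u)\|_\infty\le\frac1t+\frac6R\le\frac7R .
\]

The left kernel of $A$ is spanned by integer vectors $y$ with $\|y\|_1\le H$, for a bounded $H\geq1$.
Take $R=7H+1$.
Then each $yA'\beta(u)$ is an integer of absolute value less than $1$, so it is zero.
Therefore $Av_0+A'\beta(u)=0$ for some rational vector $v_0$.
By Cramer's rule we can choose $v_0$ so that $\nu v_0$ is integral, for a bounded $\nu$ depending only on $m$.

Define an odd function $\varphi$ by $\varphi(j)=j+\theta\beta(j)$ on the exponents of blocks of labels, by $\varphi(v)=v+\theta v_0$ on the entries of $v$, and as the identity elsewhere.
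It satisfies the junction conditions.
\end{proof}

\section{Solutions with few pieces}\label{sec:pieces}

\begin{lemma}\label{lem:pieces}
There is a bounded integer $K\geq1$ such that every satisfiable triangular system has a solution in which each value is a concatenation of at most $K$ pieces.
\end{lemma}

The idea is to factorise a shortest solution by a local rule into words of boundedly many pieces, and to treat these words as new letters.
The rule respects concatenation except near the junctions.
So we obtain a satisfiable system of bounded length over the new letters, to which Lemma~\ref{lem:makanin} applies.

\begin{proof}
Fix a shortest solution $h$ of $\Sy^*$.
By a \emph{value} we mean $h(X)$ for a term $X$ of $\Sy^*$.

Form a graph on the letter positions of the labels and of the values, identifying the positions of $h(\ov X)$ with those of $h(X)$ in reverse order.
Each equation of $\Sy^*$ becomes a concatenation $s=pq$, and we join every position of $s$ to the corresponding position of $p$ or $q$.
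Every component of this graph contains a position of a label.
Otherwise, deleting the letters of that component would give a shorter solution.

In particular, every letter of a value is a piece.
For a subword $w$ of a value or of a label, let $\pc(w)$ be the least number of pieces whose concatenation is $w$.
This number is invariant under inversion, does not grow when passing to subwords, and is subadditive.

Put $\rho=2E+1$, with $E$ from Lemma~\ref{lem:exponent}.
We first observe:
\begin{equation}\label{eq:periodic}
\text{if a subword $w$ of a value is a prefix of $ccc\cdots$ for a piece $c$, then $\pc(w)<\rho$.}
\end{equation}
This is clear when $|w|\le2|c|$.
Otherwise $c$ is cyclically reduced.
Let $c_0$ be its primitive root and let $e\geq1$ be the largest number such that $c_0^e$ is a piece.
By Lemma~\ref{lem:exponent}, $w$ is a prefix of $c_0^{E(e+1)}$, and so of $(c_0^e)^{2E}$.
This proves~\eqref{eq:periodic}.

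\subparagraph{Keys}
For each value $p$ of a leg or of the inverse of a leg with $\pc(p)\geq\rho$, take its shortest prefix $\kappa$ with $\pc(\kappa)=\rho$.
These prefixes and their inverses are the \emph{keys}, and there are boundedly many of them.
A \emph{mark} of a word is a point between letters at which an occurrence of a key begins or ends.

\emph{Marks are sparse.}
Suppose that two occurrences of the same key $\kappa$ begin at different points and that the word $c$ between these points is a piece.
Then $\kappa$ is a prefix of $c\kappa$, hence of $ccc\cdots$, contrary to~\eqref{eq:periodic}.
By inversion, the same holds for the ends of occurrences.
So any subword with boundedly many pieces contains boundedly many marks of the surrounding word.

\emph{Marks are dense.}
Let $w$ be a subword of a value with $\pc(w)\geq2\rho$.
Take a path in the graph from a position of $w$ to a position of a label, and carry the occurrence of $w$ or $\ov w$ along it.
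As $w$ is not a piece, this fails at some step.
At the first failure the occurrence straddles the junction in some equation $s=pq$.
It is then the concatenation of a suffix of $p$ and a prefix of $q$, and one of these needs at least $\rho$ pieces.
Hence $w$ contains a key.

\subparagraph{The short system}
The marks cut every value and every label into nonempty \emph{chunks}.
A chunk $w$ has $\pc(w)<2\rho$, since a key inside it would have to be all of $w$.
A label contains no key, so it has at most one chunk.

Let $F'$ be the free group with one generator for each pair $\{w,\ov w\}$, where $w$ is a chunk, and let $\ev\colon F'\to F$ be the evaluation homomorphism.
For a value or label $w$, let $\chi(w)\in F'$ be the product of the symbols of its chunks.
Then $\chi(\ov w)=\ov{\chi(w)}$ and $\ev(\chi(w))=w$.

Consider an equation $s=pq$.
The only marks of $s$ that are not marks of $p$ or $q$ come from keys straddling the junction.
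Let $p'$ be the shortest suffix of $p$ that consists of whole chunks of $p$, includes the last chunk if there is one, and contains the parts in $p$ of all straddling keys.
Define a prefix $q'$ of $q$ symmetrically.
Then $\pc(p'),\pc(q')\le3\rho$, and outside $p'q'$ the chunks of $s$ coincide with those of $p$ and $q$.

Let $\xi_p,\xi_q,\xi_s\in F'$ be the products of the chunks of $p$ in $p'$, of $q$ in $q'$ and of $s$ in $p'q'$.
They have bounded length, because marks are sparse.
With $\xi=\ov{\xi_p}\,\xi_s\,\ov{\xi_q}$ we have
\[
\chi(s)=\chi(p)\,\xi\,\chi(q),\qquad \ev(\xi)=1 .
\]

In each equation of $\Sy^*$ insert the corresponding $\xi$ between the two legs, and replace each label $a$ by $\chi(a)$.
The resulting system over $F'$ has bounded length and is solved by $\chi\circ h$.
By Lemma~\ref{lem:makanin} it has a solution with values of bounded length.
Applying $\ev$ gives a solution of $\Sy^*$ in which each value is a product of boundedly many chunks and their inverses, and so a concatenation of boundedly many pieces.
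\end{proof}

\section{Reducing the system}

Let $\Sy$ be tight and let $\Lambda$ be the total length of its labels.
We use two bounded integers $B$ and $D$.
The number $B$ is fixed in Lemma~\ref{lem:branch} and does not depend on $D$.
The number $D$ is fixed afterwards, in Lemma~\ref{lem:shrink}.
Assume that $\Lambda\geq D$ and put $\delta=\lfloor\Lambda/D\rfloor$, so that $D\delta\le\Lambda\le2D\delta$.

A \emph{window} is a subword of a label that has length $4\delta$ and is preceded in the label by a number of letters divisible by $2\delta$.
It is \emph{periodic} if it has a period at most $\delta$.
The \emph{anchors} are the non-periodic windows and their inverses.
There are at most $2D$ anchors, and two occurrences of the same anchor begin more than $\delta$ letters apart.
So the labels contain at most $4D^2$ occurrences of anchors, and all of them can be found in linear time.

The \emph{weight} $\omega(w)$ of $w\in F$ is one plus the largest number of pairwise disjoint occurrences of anchors in $w$.
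It is invariant under inversion and does not grow when passing to subwords.
In a family of disjoint occurrences at most one straddles a given junction, so
\[
\omega(uv)\le\omega(u)+\omega(v)\qquad\text{for all }u,v\in F .
\]
The weights of the labels are computed greedily from the lists of occurrences.

\subsection{Some label has large weight}

\begin{lemma}\label{lem:branch}
There is a bounded integer $B$, independent of $D$, with the following property.
If some label has weight greater than $B$, then one can compute in linear time a bounded list of triangular systems of bounded size such that $\Sy$ is satisfiable if and only if one of them is.
Each system on the list either
\begin{enumerate}
\item has fewer triangles than $\Sy$, or
\item has fewer variables, no more triangles and no larger size than $\Sy$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be as in Lemma~\ref{lem:pieces}.
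Define
\[
\mu_0=1,\qquad \mu_{i+1}=(3K+4)(K\mu_i+3),\qquad B=6(4m+1)\,\mu_{mK+1}.
\]

\subparagraph{The list}
A \emph{known word} is a piece that begins with an anchor and ends with an anchor.
There are boundedly many known words.
A \emph{scheme} consists of two choices.

First, for each variable $X$ we choose an expression
\[
\widehat X=Z_0u_1Z_1\cdots u_lZ_l,\qquad 0\le l\le K,
\]
where the $u_i$ are known words and the $Z_i$ are fresh variables, called \emph{gaps}.

Second, in each equation we substitute these expressions and write the three sides around a circle, without reducing.
We choose pairwise disjoint chords of this circle.
Each end of a chord must be the midpoint of an occurrence of an anchor inside one of the words $u_i$, $\ov{u_i}$ or inside the label.
The chords cut the disc into \emph{cells}.
For each cell we read the arcs on its boundary in cyclic order and require their product to be $1$.

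Let $\Sy'$ be the system of all these cell equations.
The cell equations of a disc imply the equation written around it, as one sees by removing outermost cells one at a time.
So every solution of $\Sy'$ gives a solution of $\Sy$.

There are boundedly many schemes.
For each of them apply elimination to $\Sy'$, and discard the scheme if $\Sy'$ is rejected.
Call a gap \emph{determined} if elimination computes its value.
We add systems to the list by two rules.
\begin{enumerate}
\item If the remaining system has excess smaller than the number of triangles of $\Sy$, add its triangular form from Lemma~\ref{lem:triangular}.
\item If all gaps of some variable $X$ are determined, substitute the resulting value of $\widehat X$ for $X$ in $\Sy$, apply elimination, and add the result unless it is rejected.
\end{enumerate}
These systems have the stated form and are computed in linear time.
If one of them is satisfiable, so is $\Sy$.
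It remains to prove the converse.

\subparagraph{The scheme of a solution}
Suppose that $\Sy$ is satisfiable.
Take a solution $h$ from Lemma~\ref{lem:pieces} and fix a factorisation of the value of each variable into at most $K$ pieces.
At most $mK$ pieces are used in total.
So for some $i\le mK$, none of them has weight in the interval $(\mu,M]$, where $\mu=\mu_i$ and $M=\mu_{i+1}$.

In every piece of weight greater than $M$, take the subword from the beginning of its first anchor to the end of its last anchor.
It is a known word of weight greater than $M$.
These subwords are the words $u_1,\dots,u_l$ of $\widehat X$, and the remaining parts of $h(X)$ are the values of the gaps.
The value of a gap consists of at most $K$ pieces of weight at most $\mu$ and two words without anchors.
So its weight is at most $K\mu+2$.

Now consider the tripod of one equation under $h$.
Each occurrence of a gap traverses a segment of the tripod, which is a single vertex if its value is empty.
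Let $G$ be the union of these segments and the centre.
It is a union of at most $3K+4$ segments.
It contains the tips, because each tip is an end of a side that is a term.

The rest of the tripod consists of \emph{free segments}, which have both ends in $G$ and no branching in between.
Along a free segment, each of the two sides traversing it stays inside one known word or inside the label.
In every free segment that contains an anchor, choose one occurrence of an anchor and join its midpoints on the two sides by a chord.
This completes the scheme.

The cells correspond to the parts into which the chosen midpoints divide the tripod.
The boundary of a cell spells a closed path in the tree, so the values of the gaps solve $\Sy'$.
Hence if either rule applies to this scheme, it adds a satisfiable system to the list.
We show that one of them does apply, using the following fact:
\begin{equation}\label{eq:cell}
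\text{the path between two points of $G$ in the same cell has weight at most $M$.}
\end{equation}
Indeed, this path contains no chosen midpoint, so the free segments on it contain no anchors.
It therefore splits into at most $3K+4$ subwords of values of gaps or their inverses, and at most $3K+3$ words of weight $1$.
The total is at most $(3K+4)(K\mu+3)=M$.

Two gaps on the same side are separated by a known word of weight greater than $M$.
By~\eqref{eq:cell}, a cell contains at most one gap from each side.
Only the cell containing the centre meets all three sides, and in a link one of the sides has no gaps.
So every cell equation has at most two occurrences of gaps, except that the central cell of a triangle may have three.

\subparagraph{One of the rules applies}
Suppose that neither rule applies.
Then the central cell of every triangle contains three occurrences of undetermined gaps, and every variable has an undetermined gap.
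Moreover, since elimination has finished, no cell contains exactly one occurrence of an undetermined gap.

For a term $X$, let $g(X)$ be the prefix of $h(X)$ that precedes its first undetermined gap.
We claim that every edge of the end graph, from $X$ to $Y$ with label $a$, satisfies
\begin{equation}\label{eq:edge}
\omega\bigl(\ov{g(X)}\,a\,g(Y)\bigr)\le M .
\end{equation}
Place the tripod of the corresponding equation so that $X$ starts at the vertex $1$ and $Y$ starts at the vertex $a$.
The word in~\eqref{eq:edge} spells the path between the beginnings of their first undetermined gaps.
By~\eqref{eq:cell} it suffices to show that these two gaps lie in the same cell.

If the edge comes from a triangle, then $X$ and $Y$ start at the same tip and pass through the same cells until they reach the central one.
Each earlier cell contains an undetermined gap of both sides or of neither, and the central cell contains one of each.
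So their first undetermined gaps lie in the same cell.

In a link, every cell contains an undetermined gap of both variable sides or of neither.
These two sides visit their common cells in the same order.
So their first undetermined gaps share a cell, and so do their last ones.
This covers both edges of the link and proves~\eqref{eq:edge}.

Fix a component of the end graph and a term $X_0$ in it, and put $g_0=g(X_0)$.
By (T1), any term $X$ of this component is joined to $X_0$ by fewer than $2m$ edges with empty label.
By~\eqref{eq:edge} we get $\omega(\ov{g_0}\,g(X))\le2mM$.
Using~\eqref{eq:edge} once more, every label $a$ of the component satisfies $\omega(\ov{g_0}\,a\,g_0)\le(4m+1)M$.
Lemma~\ref{lem:tight} now gives $\omega(a)\le6(4m+1)M\le B$.
This holds in every component, contrary to the assumption of the lemma.
\end{proof}

\subsection{All labels have small weight}

Put $L=2Bm$, and let $R$ and $\nu$ be as in Lemma~\ref{lem:rescale}.

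\begin{lemma}\label{lem:shrink}
Let $D=32\,\nu L R^{2L+1}$.
If all labels have weight at most $B$, then one can compute in linear time an equisatisfiable tight system that differs from $\Sy$ only in its labels, and whose labels have total length at most $(1-\frac1{8L})\Lambda$.
\end{lemma}

\begin{proof}
We find a period that covers a large part of the labels, approximate the exponents of its blocks, and apply Lemma~\ref{lem:rescale}.

\subparagraph{The period}
The even-numbered windows of a label are pairwise disjoint, and so are the odd-numbered ones.
So a label has at most $2B-2$ non-periodic windows.
Two consecutive periodic windows overlap in $2\delta$ letters, so by the Fine--Wilf lemma they have the same least period.
Thus a maximal sequence of consecutive periodic windows covers a subword with a period at most $\delta$, and a label has at most $2B-1$ such sequences.
Fewer than $4\delta$ letters at the end of a label lie in no window.
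There are at most $m/2$ labels, so we can cut them into at most $L$ \emph{parts} in total, each with a period at most $4\delta$.

The longest part has length at least $\Lambda/L\geq16\delta$.
Take its prefix whose length is its least period.
This prefix is primitive; let $c$ be an unbordered rotation of it.
Then $|c|\le4\delta$, and the part contains a power of $c$ covering at least half of its length.
In particular $c$ is cyclically reduced.
If $N$ is the largest absolute value of the exponent of a $c$-block in the labels, then
\[
N|c|\geq\frac{\Lambda}{2L}.
\]

Call a $c$-block of a label \emph{long} if it has at least $8\delta$ letters.
If a long block lies inside a part, then by the Fine--Wilf lemma the whole part has period $|c|$, and so it contains no other block.
Every other long block has a boundary between parts in its interior.
Hence there are at most $2L$ long blocks.

\subparagraph{The new exponents}
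By Dirichlet's theorem on simultaneous approximation, there is an integer $d$ with $1\le d\le R^{2L}$ such that $dj/N$ is within $1/R$ of an integer for the exponent $j$ of every long block.
We find $d$ by trying all values, and put $t=N/d$.
Then
\[
t|c|\geq\frac{D\delta}{2LR^{2L}}=16\nu R\delta .
\]
So $t\geq4\nu R$, and the exponent $j$ of a block that is not long satisfies $|j|\le t/R$.
Consequently, for every block of a label, the integer $\beta(j)$ nearest to $j/t$ satisfies $|j-t\beta(j)|\le t/R$.

Choose a multiple $\theta$ of $\nu$ in $[t/4,t/2]$, and replace every block $c^j$ of the labels by $c^{j'}$, where $j'=j-\theta\beta(j)$.
By Lemma~\ref{lem:rescale}, if $\Sy$ is satisfiable then so is the new system.

For the converse let $t'=t-\theta\geq t/2\geq R$.
We have
\[
|j'-t'\beta(j)|=|j-t\beta(j)|\le 2t'/R .
\]
If $\beta(j)=0$ then $j'=j$.
Otherwise $j'$ is nonzero and has the sign of $j$.
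So the new labels are reduced as written, and their $c$-blocks are exactly the words $c^{j'}$.
Lemma~\ref{lem:rescale}, applied to the new system with $t'$, restores the original labels.
Hence the two systems are equisatisfiable.

Empty labels stay empty and the other labels keep their first and last letters, so the new system is tight.
No block grows, and the longest one loses $\theta d|c|\geq N|c|/4\geq\Lambda/(8L)$ letters.
All steps take linear time.
\end{proof}

\subsection{Algorithm and running time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Transform the input by Lemma~\ref{lem:triangular} and call the following recursive procedure on the result.
\begin{enumerate}
\item Make the system tight (Lemma~\ref{lem:maketight}) and compute $B$ and $D$ from its size.
\item If $\Lambda<D$, the system has bounded length. Decide it by Makanin's algorithm.
\item Otherwise compute the anchors. If some label has weight greater than $B$, call the procedure on every system from Lemma~\ref{lem:branch} and accept if one of these calls accepts.
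\item Otherwise apply Lemma~\ref{lem:shrink} and return to Step~2.
\end{enumerate}
Correctness follows from the cited lemmata.

Within one call, each pass through Steps 2--4 takes time at most a bounded multiple of $\Lambda+1$.
Each application of Step~4 multiplies $\Lambda$ by at most $1-\frac1{8L}$.
So one call takes linear time, not counting its recursive calls.
It makes boundedly many of those, on systems of bounded size whose length is at most a bounded multiple of the length of its own input.

Along a branch of the recursion the number of triangles never grows, and initially it is at most $m$.
So at most $m$ steps of a branch are of the first kind in Lemma~\ref{lem:branch}, and each of them increases the size at most by a computable function.
Steps of the second kind do not increase the size and reduce the number of variables, so only boundedly many of them occur in a row.
Thus the depth of the recursion and the sizes of all systems in it are at most a computable function of the original $m$.
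The same follows for the number of calls and for the ratio of the length of any system to $n$.
The total time is therefore at most $f(m)\cdot n$ for a computable $f$.
\end{proof}

\section{Positive formulas and lower bounds}

\subsection{Positive formulas}

Let $F_\infty$ be the free product of $F$ with a free group of countably infinite rank.
We use two published results.
\begin{itemize}
\item Merzlyakov's theorem~\cite{Mer} (see also~\cite{KM}): if $F$ is non-abelian, then a positive sentence with constants from $F$ holds in $F$ if and only if it holds in $F_\infty$.
\item Sela's theorem~\cite{Sel}: the common first-order theory of the non-abelian free groups is stable. In particular, for every formula $\Psi(\mathbf U,\mathbf Y)$ there is an $N$ such that no $N$ tuples $\mathbf y_1,\dots,\mathbf y_N$ in $F_\infty$ are \emph{shattered}. Being shattered means that for every $I\subseteq\{1,\dots,N\}$ there is a tuple $\mathbf u$ such that $\Psi(\mathbf u,\mathbf y_i)$ holds exactly for $i\in I$.
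\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
Constants of $\Phi$ can be treated as further parameters, and by Merzlyakov's theorem we may work in $F_\infty$.
Call a tuple \emph{fresh} for $\mathbf p$ if it consists of distinct free generators that do not occur in $\mathbf p$.
We show that for every positive $\Phi(\mathbf P)$ there is a positive existential $\Psi(\mathbf P,\mathbf Y)$ such that
\[
\Phi(\mathbf p)\iff\Psi(\mathbf p,\mathbf y)\qquad\text{for all $\mathbf p$ in $F_\infty$ and all $\mathbf y$ fresh for $\mathbf p$.}
\]
This suffices, because $\Psi$ is a fixed disjunction of systems of equations, to which Theorem~\ref{thm:main} applies.
We use induction on the number of quantifiers in a prenex form of $\Phi$.
For quantifier-free $\Phi$ take $\Psi=\Phi$.

Let $\Phi=\forall X\,\Phi'(\mathbf P,X)$ and let $y$ be fresh for $\mathbf p$.
For every $g\in F_\infty$, some surjective endomorphism fixes $\mathbf p$ and sends $y$ to $g$.
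Surjective homomorphisms preserve positive formulas, so $\Phi(\mathbf p)$ is equivalent to $\Phi'(\mathbf p,y)$.
The induction hypothesis for $\Phi'$ gives the claim.

Let $\Phi=\exists X\,\Phi'(\mathbf P,X)$.
Take $\Psi'(\mathbf P,X,\mathbf Y)$ from the induction hypothesis and $N$ from Sela's theorem for $\Psi'$, and put
\[
\Psi=\exists X\,\bigwedge_{i\le N}\Psi'(\mathbf P,X,\mathbf Y_i).
\]
Let $(\mathbf y_1,\dots,\mathbf y_N)$ be fresh for $\mathbf p$.
If $\Phi'(\mathbf p,x)$ holds for some $x$, then after permuting the generators outside $\mathbf p$ we may assume that $x$ avoids all $\mathbf y_i$.
So $\Psi$ holds.

Conversely, suppose that $\Psi'(\mathbf p,x,\mathbf y_i)$ holds for all $i$ but $\Phi'(\mathbf p,x)$ fails.
Then $\Psi'(\mathbf p,x,\mathbf y)$ fails for every $\mathbf y$ fresh for $(\mathbf p,x)$.
Given $I$, let $\sigma$ be the automorphism that swaps the tuples $\mathbf y_i$, $i\notin I$, with pairwise disjoint tuples fresh for $(\mathbf p,x,\mathbf y_1,\dots,\mathbf y_N)$.
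Then $\Psi'(\mathbf p,\sigma(x),\mathbf y_i)$ holds exactly for $i\in I$.
So the tuples $\mathbf y_i$ are shattered, a contradiction.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
We reduce from the problem of finding a clique of size $k\geq2$ in a loopless graph whose vertices are the numbers $1,\dots,N$.
List its edges, in both orientations, as $(u_1,v_1),\dots,(u_r,v_r)$; we may assume $r\geq1$.
The letters are $a,b,c$.
Both reductions use the equations $aX_i=X_ia$ for $i\le k$, which force $X_i=a^{x_i}$ for some $x_i$.

In the free monoid, let $T$ be the concatenation of the words $b\,a^{u_e}c\,a^{v_e}b$ for $e\le r$.
For all $i<j$ add the equation
\[
Y_{ij}\,bX_icX_jb\,Z_{ij}=T .
\]
It can be satisfied exactly when $(x_i,x_j)$ is an edge.
The system has $2k^2$ occurrences of variables.

In the free group, for $i<j$ and $e\le r$ put
\[
W_e=c^e\,X_ibX_j\,(a^{u_e}ba^{v_e})^{-1}\,c^{-e},
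\]
and require the balanced iterated commutator of $W_1,\dots,W_r$ to be $1$.
This commutator has $\Ocomp(r^2)$ factors $W_e^{\pm1}$.
If $(x_i,x_j)$ is an edge, then some $W_e$ is trivial, and so is the commutator.
Otherwise the $W_e$ are nontrivial elements of distinct factors of the free product of the subgroups $c^e\langle a,b\rangle c^{-e}$.
They then freely generate a free group, and the commutator is nontrivial.
The system has polynomial length and $k$ variables.
\end{proof}

\end{document}
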